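\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Or}{O}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Frequencies of Picard Rank Jumps]{Frequencies of Picard Rank Jumps for Ordinary K3 Surfaces over Finite Fields}
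\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the ordinary K3 surfaces of fixed degree over $\F_q$ with each Picard rank. For $2\le\rho\le20$, Picard rank $\rho$ occurs with probability asymptotic to $c\,q^{-(\rho-2)/2}$, where $c$ is a sum of Euler products. Geometric Picard rank $\rho\ge4$ occurs with probability of exact order $q^{-(\rho-3)/2}$, and we obtain an asymptotic formula for $\rho=4$. It follows that the ordinary reductions of almost all quartic surfaces over $\Q$, in a suitable range, obey the square root law observed by Costa and Tschinkel. We also show that an ordinary elliptic K3 surface has Mordell--Weil rank $r$ with probability of order $q^{-(r-1)/2}$ for every $1\le r\le18$, in agreement with the heuristic of Park, Poonen, Voight and Wood.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a K3 surface over $\Q$ and let $X_p$ be its reduction at a good prime. The geometric Picard rank $\rho(\overline X_p)$ is even by the Tate conjecture, and the monodromy of $X$ can force it to be larger still. Charles \cite{Cha} determined the smallest forced value, and Huang \cite{Hua} computed the density of the primes at which each forced value occurs. The primes at which the rank exceeds its forced value have density zero, and these results do not measure how frequent they are. For quartics of Picard rank one, Costa and Tschinkel \cite{CT} found numerically that $\rho(\overline X_p)\ge4$ with probability proportional to $p^{-1/2}$. We prove this law on the ordinary locus of the moduli space, and we find the corresponding law for every larger rank.

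\subsection{Asymptotic formulas for Picard rank jumps}
Throughout, $q=p^f$. We write $\rho(X)$ and $\rho(\overline X)$ for the Picard ranks of a surface over $\F_q$ and over $\overline\F_q$. Objects are counted with weight $1/\#\mathrm{Aut}$. The moduli space of polarized K3 surfaces of a given degree has about $q^{19}$ points over $\F_q$.

\begin{theorem}\label{thm.main}
Fix $d\ge1$ and let $q\to\infty$ through powers of primes $p>2d+4$. Consider the ordinary K3 surfaces $X/\F_q$ with a primitive polarization of degree $2d$.
\begin{enumerate}
\item For $2\le\rho\le20$, the number with $\rho(X)=\rho$ is $(c_\rho(q)+o(1))\,q^{19-(\rho-2)/2}$.
\item The number with $\rho(\overline X)=4$ is $(c(q)+o(1))\,q^{19-1/2}$.
\item For even $\rho$ with $4\le\rho\le20$, the number with $\rho(\overline X)=\rho$ is $\asymp q^{19-(\rho-3)/2}$.
\end{enumerate}
Here $c_\rho(q)$ and $c(q)$ are finite sums of Euler products, bounded above and below by positive constants depending only on $d$.
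\end{theorem}

The Euler products are given in \eqref{eq.constant}. The prime $p$ may stay fixed or grow.

\begin{rem}
Ordinarity enters through Taelman's description of K3 surfaces by lattices. We do not count the non-ordinary surfaces. When $f\ge3$ they are too few to affect the terms of relative size $q^{-1/2}$; see Corollary \ref{cor.all}.
\end{rem}

\subsection{Previous works}
Infinitude of Picard rank jumps is proved over number fields in \cite{SSTT}, and over function fields, under various hypotheses, in \cite{MST,JSY,Hua}. These arguments use intersection theory and do not give the frequency of jumps.

The closest counting result is due to Achter and Howe \cite{AH}. They show that a principally polarized abelian surface over $\F_q$ is split with probability $q^{-1/2}$, up to powers of $\log q$. This concerns the first jump on an orthogonal Shimura variety of dimension three. We work in dimensions $18$ and $19$, treat every jump, and lose no logarithms.

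Our method descends from Gekeler's product formula for elliptic curves \cite{Gek} and its extension to abelian varieties \cite{AAGG}. Such products were averaged by David, Koukoulopoulos and Smith \cite{DKS}, and by Ma and Yap \cite{MY}, who also use a Chebotarev theorem for families of fields. The averages in those papers are governed by regular semisimple Frobenius elements. A large Picard rank makes Frobenius singular, and this is the main new difficulty.

\subsection{Ranks of elliptic curves and reductions of quartics}
Park, Poonen, Voight and Wood \cite{PPVW} predict that an elliptic curve over $\Q$ of height $H$ has rank at least $r$ with probability $H^{-(r-1)/24+o(1)}$. Their model is calibrated by the expected size $H^{1/12}$ of the Tate--Shafarevich group in rank zero. For an elliptic K3 surface over $\F_q$, the Artin--Tate formula replaces this size by $q$. The analogous prediction is therefore $q^{-(r-1)/2}$.

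\begin{theorem}\label{thm.elliptic}
Let $1\le r\le18$ and let $q\to\infty$ through powers of primes $p\ge5$. Among all pairs $g_4,g_6\in\F_q[t]$ of degrees at most $8$ and $12$, consider those for which $y^2=x^3+g_4x+g_6$ defines an ordinary elliptic K3 surface of Mordell--Weil rank $r$ over $\F_q(t)$. Their proportion is
\[(c'_r(q)+o(1))\,q^{-(r-1)/2},\qquad c'_r(q)\asymp1.\]
\end{theorem}

Feng, Landesman and Rains \cite{FLR} proved, for curves of any fixed height, that rank at least two has probability tending to zero with a small power saving.

For an integral quartic form $G$ in four variables, let $\pi_G(B)$ be the number of primes $p\le B$ such that $G$ defines a smooth ordinary surface modulo $p$ of geometric Picard rank at least $4$. For a generic quartic the forced rank is $2$, so these are the ordinary primes in the set $\Pi_{\rm jump}$ of \cite{CT}.

\begin{theorem}\label{thm.quartic}
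There is a constant $\bar c>0$ with the following property. Let $B\to\infty$ and $Z/B^2\to\infty$. Then all but a proportion $o(1)$ of the quartic forms $G$ with coefficients in $[-Z,Z]$ satisfy
\[\pi_G(B)=(\bar c+o(1))\frac{\sqrt B}{\log B}.\]
The same formula holds for the average of $\pi_G(B)$ over all these forms.
\end{theorem}

\subsection{Proof strategies}
The characteristic polynomial of Frobenius on primitive cohomology is $CP$, where $C$ is a product of cyclotomic polynomials and $P$ is irreducible of degree $2k$. The Picard rank is read from $C$. On a moduli space of dimension $b$, we show that each polynomial $CP$ accounts for at most $q^{b/2+\eps}$ surfaces, and for about $q^{b/2}$ on average. For fixed $C$ there are about $q^k$ choices of $P$ if $C(1)=C(-1)=0$. Otherwise a square condition leaves at most about $q^{k-1/2}$. This explains all the exponents above.

The number of surfaces with a given polynomial is expressed by products of orbital integrals at singular elements. The general bound for these integrals in \cite{ST} loses a power of $\ell$ at every prime $\ell$ dividing a discriminant, which is too much here. We remove this loss by bounding all moments of the orbital integral uniformly in $\ell$, using resolution of singularities, and then passing from moments to values by Hensel's lemma. The link between bounded densities, singularities and uniformity in $\ell$ is suggested by \cite{AA,CGH}. We then evaluate the integrals at mildly degenerate primes, and average over $P$ with a sieve.

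\subsection{Organization of the paper}
\S2 translates the problem into lattices and states the results that we quote. \S3 proves the mass formula and estimates its local factors. \S4 averages the formula over $P$. \S5 deduces the theorems above.

\section{Preliminaries}

\subsection{Frobenius lattices}
Lattices are even, with $Q(v)=(v,v)/2$. The determinant of a quadratic space is the product of the values of $Q$ on an orthogonal basis, modulo squares. The spinor norm $\theta$ sends the reflection in $v$ to $Q(v)$.

Fix a lattice $L$ of signature $(b,2)$. Put $n=b+2$, $V=L\otimes\Q$, $L_\ell=L\otimes\Z_\ell$ and $D_L=\#(L^\vee/L)$. Fix open subgroups $K_\ell\subset\Or(L_\ell)$, with equality for $\ell\nmid D_L$, and put $K=\prod K_\ell$. We consider odd primes $p$ with $K_p=\Or(L_p)$, and choose an embedding $\iota\colon W(\F_q)\to\mathbb C$. Implied constants may depend on $L$, $K$ and $\eps$, but never on $q$ or $\ell$.

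\begin{defn}
A \emph{Frobenius lattice} is a pair $(g,\ph)$, with $g\in\Or(V)(\A_f)/K$ and $\ph\in\Or(V)(\Q)$, such that the elements $\ph_\ell=g_\ell^{-1}\ph g_\ell$ satisfy the following conditions.
\begin{enumerate}
\item[(F1)] $\ph_\ell\in K_\ell$ for $\ell\ne p$.
\item[(F2)] $L_p=(\Z_pe\oplus\Z_pe')\perp L''$, where $(e,e')=1$, $\ph_pe=\alpha e$, $\ph_pe'=\alpha^{-1}e'$, $\alpha\in q^{-1}\Z_p^\times$ and $\ph_pL''=L''$.
\item[(F3)] The $\iota(\alpha)$-eigenline of $\ph$ is spanned by a vector $v$ with $(v,\bar v)<0$.
\end{enumerate}
Isomorphisms are given by $\Or(V)(\Q)$. The \emph{mass} of a family of Frobenius lattices is the weighted number of its isomorphism classes.
\end{defn}

For $H\in\Z[y]$ of degree $k\ge1$ with leading coefficient $q$, we always write
\[h=H/q,\qquad P(T)=T^kh(T+T^{-1}).\]
We call $H$ \emph{admissible} if its second coefficient is prime to $p$, its roots lie in $(-2,2)$, and $P$ has no cyclotomic factor. Then $P$ is irreducible. Indeed, it has only two roots $\alpha^{\pm1}$ that are not $p$-adic units. These are roots of the same irreducible factor, and any other factor would be cyclotomic by Kronecker's theorem.

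For a product $C$ of cyclotomic polynomials of degree $n-2k$, write
\[C=(T-1)^{a_+}(T+1)^{a_-}C_0,\qquad C_0(\pm1)\ne0.\]
There are finitely many such $C$. Let $V_\pm$ be the $\pm1$-eigenspaces of an isometry with characteristic polynomial $CP$. The next lemma is essentially known; compare \cite{KS,BT}.

\begin{lemma}\label{lem.shape}
Let $(g,\ph)$ be a Frobenius lattice.
\begin{enumerate}
\item The isometry $\ph$ is semisimple, with characteristic polynomial $CP$ for some $C$ and some admissible $H$.
\item We have $\theta(\ph)=qu$ for a positive squarefree $u\mid2D_L$, and $V_\pm$ have determinants
\begin{equation}\label{eq.dets}
d_+=u\,H(2)\,C_0(1)\det V,\qquad d_-=u\,(-1)^kH(-2)\,C_0(-1).
\end{equation}
\item For fixed $C$, the number of $H$ that occur is $O(q^k)$. It is $O(q^{k-1/2})$ if $a_+a_-=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F3), $\ph$ lies in a compact subgroup $\SO(2)\times\Or(b)$. So it is semisimple, its eigenvalues lie on the unit circle, and its spinor norm is positive. Now (F1) and (F2) give (1). They also show that $\theta(\ph)/q$ has even valuation at every prime not dividing $2D_L$.

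On $(V_+\oplus V_-)^\perp$, the determinant is $(PC_0)(1)\,(PC_0)(-1)$, because $\ph-\ph^{-1}$ is skew and invertible there. The spinor norm there is $(PC_0)(-1)$ by Zassenhaus's formula \cite{Zas}. The spinor norm of $-1$ on $V_-$ is $\det V_-$. These facts give \eqref{eq.dets}.

The coefficients of $H$ are $O(q)$. If $a_\pm=0$, then $d_\pm$ is a square, which leaves $O(\sqrt q)$ values for $H(\pm2)$. This proves (3).
\end{proof}

The same computation proves \eqref{eq.dets} for any semisimple isometry of $V\otimes\Q_\ell$ with characteristic polynomial $CP$ and spinor norm $qu$. We call the positive definite lattice $gL\cap\ker C(\ph)$ the \emph{algebraic lattice}. It is stable under $\ph$. A \emph{root} is a vector in it with $Q=1$.

\subsection{Ordinary K3 surfaces}
Consider triples $(M,F,\mathcal K)$ of the following kind. The lattice $M$ is a K3 lattice, and $F$ is a semisimple endomorphism with $(Fv,Fv')=q^2(v,v')$ whose eigenvalues have absolute value $q$. There is a decomposition $M\otimes\Z_p=M^0\oplus M^1\oplus M^2$, with ranks $1,20,1$ and $FM^s=q^sM^s$. Its base change along $\iota$ is the Hodge structure of a complex K3 surface. Finally, $\mathcal K$ is an $F$-stable Weyl chamber in the positive cone of
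\[\NS(M,F)=\{v\in M:F^jv=q^jv\text{ for some }j\ge1\}.\]

\begin{theorem}[Taelman {\cite{Tae}}]\label{thm.taelman}
The canonical lift defines a fully faithful functor from the groupoid of ordinary K3 surfaces over $\F_q$ to that of such triples. It identifies $\Pic\overline X$ with $\NS(M,F)$, Frobenius with $F$, and the ample cone with $\mathcal K$. A triple is in its image if $\mathcal K$ contains an integral class of square less than $p-4$, or if $p\ge5$ and $\NS(M,F)$ contains a hyperbolic plane.
\end{theorem}

The positivity of the Hodge structure is not listed among the axioms of \cite{Tae}. It holds for the triple of a surface and is used there to apply the surjectivity of the period map, so we have made it explicit. It corresponds to (F3).

Let $U$ be the hyperbolic plane. After reversing the sign of the cup product, the orthogonal complements of a polarization and of $U$ in the K3 lattice are
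\begin{equation}\label{eq.K3lattices}
L=U^2\oplus E_8^2\oplus\langle2d\rangle\quad(b=19),\qquad L=U^2\oplus E_8^2\quad(b=18).
\end{equation}
For these lattices, $K_\ell$ will be the subgroup acting trivially on $L_\ell^\vee/L_\ell$.

\begin{proposition}\label{prop.dictionary}
\begin{enumerate}
\item Let $p>2d+4$. Ordinary K3 surfaces with a primitive polarization of degree $2d$ are equivalent to Frobenius lattices without roots for the first lattice in \eqref{eq.K3lattices}. We have $\rho(X)=1+a_+$ and $\rho(\overline X)=22-2k$.
\item Let $p\ge5$. Ordinary elliptic K3 surfaces with a section and with irreducible geometric fibres are equivalent to Frobenius lattices without roots for the second lattice. The Mordell--Weil rank is $a_+$. Those with a reducible fibre map faithfully, with bounded fibres, to Frobenius lattices with a root, and their rank is at most $a_+$.
\end{enumerate}
\end{proposition}

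\begin{proof}
Let $N$ be the lattice spanned by the polarization, or by the fibre $e$ and the section $s$. Its primitive embedding in the K3 lattice is unique up to isometry. So gluing $gL$ to $N$, and putting $F=q(\ph\oplus1)$, identifies Frobenius lattices with pairs $(M,F)$ as above together with a primitive embedding of $N$ on which $F=q$.

In (1), the polarization lies in a chamber exactly when there is no root. This chamber is $F$-stable, and Theorem \ref{thm.taelman} applies.

In (2), if there is no root, then $s+3e$ lies in a chamber whose closure contains $e$. On the resulting surface, $e$ defines an elliptic fibration with irreducible fibres and $s$ is a section. For any elliptic K3 surface, the ample chamber has $s+2e$ in its closure, and the number of such chambers is the order of a finite Weyl group of bounded rank. The assertions on the rank follow from the Shioda--Tate formula.
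\end{proof}

\subsection{Two analytic inputs}

\begin{theorem}[Kottwitz, {\cite[Theorem A.1]{ST}}]\label{thm.kottwitz}
Let $G$ be a connected reductive group over a $p$-adic field $F$, and let $\phi\in C_c^\infty(G(F))$. Then
\[\bigl|\det(1-\mathrm{Ad}\,\gamma\mid\Lie G/\Lie G_\gamma)\bigr|^{1/2}\,O_\gamma(\phi)\]
is bounded as $\gamma$ runs over all semisimple elements of $G(F)$.
\end{theorem}

The connected centralizers fall into finitely many conjugacy classes, so any conjugation-invariant choice of their Haar measures is allowed.

\begin{theorem}[Lemke Oliver--Smith {\cite{LS}}]\label{thm.LS}
Given $N\ge2$ and $\beta>0$, there are $A_0,c>0$ with the following property. Among the nontrivial Galois extensions of $\Q$ of degree at most $N$ and discriminant at most $R\ge3$, all but $O_{N,\beta}(R^\beta)$ satisfy
\[\Bigl|\sum_{\ell\le t}\psi(\mathrm{Frob}_\ell)\Bigr|\le\frac t{\log t}\exp(-c\sqrt{\log t})\qquad(t\ge(\log R)^{A_0})\]
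for every faithful irreducible character $\psi$ of the Galois group. Ramified primes are omitted from the sum.
\end{theorem}

\section{The Mass of a Frobenius Polynomial}

Fix $C$ and $u$. Let $h_C\in\Z[y]$ be the monic separable polynomial whose roots are $\pm2$ and the numbers $\zeta+\zeta^{-1}$ with $C(\zeta)=0$. Put
\[\Delta(H)=\disc(H)\Res(H,h_C),\qquad D(h)=\disc(h)\Res(P,C).\]
For admissible $H$, the integer $\Delta(H)$ is nonzero and of size $q^{O(1)}$.

\subsection{The mass formula}
Let $I$ be the centralizer in $\Or(V)$ of a semisimple isometry $\ph$ with characteristic polynomial $CP$. It is the product of $\Or(V_+)$, $\Or(V_-)$ and unitary groups. The eigenvalues of $\ph$ on $\wedge^2V$ show that $\det(1-\mathrm{Ad}\,\ph\mid\Lie\Or(V)/\Lie I)$ is $D(h)$ times a nonzero constant depending only on $C$.

Over each completion, give $I$ the Haar measure $|\det\mathrm{Gram}|^{1/2}\prod dx_i$, where the $x_i$ are linear coordinates on $\Lie I$ and the Gram matrix is that of $\frac12\mathrm{tr}(XY)$. Multiply it by $\frac12$ for each nontrivial orthogonal factor.

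Let $H\in\Z_\ell[y]$ have leading coefficient $q$ and $\Delta(H)\ne0$. Consider the $K_\ell$-conjugacy classes of semisimple $\ph_\ell$ with characteristic polynomial $CP$ and spinor norm $qu$ that satisfy (F1), or (F2) if $\ell=p$. The \emph{weight} of such a class is
\[w(\ph_\ell)=\frac{|D(h)|_\ell^{1/2}}{\vol(I(\Q_\ell)\cap K_\ell)},\]
multiplied by $q^{-b/2}$ if $\ell=p$. Let $\Phi_\ell(H)$ be the sum of the weights. Let $\epsilon_\pm$ be the Hasse invariants of $V_\pm$, and let $\kappa$ run over the products of subsets of $\{\epsilon_\pm:a_\pm\ge2\}$. Put $\Phi_\ell^\kappa(H)=\sum\kappa(\ph_\ell)w(\ph_\ell)$.

The prime $p$ reduces to the other case. If $p$ divides the second coefficient of $H$, then $p\mid\Delta(H)$ and $\Phi_p(H)=0$. Otherwise $h=(y-\alpha-\alpha^{-1})h''$ with $h''$ integral, and
\[|D(h)|_p^{1/2}=q^{b/2}|D(h'')|_p^{1/2},\qquad|\Delta(H)|_p=|\Delta(h'')|_p.\]
So $\Phi_p(H)$ is $(1-p^{-1})^{-1}$ times the sum of type (F1) for $L''$, $h''$ and spinor norm $qu/\alpha$. If $p\nmid D_L$, then $L''$ is unimodular of determinant $-\det V$, hence is the completion of a $\Z$-lattice depending only on $L$. If $p\mid D_L$, we sum over the finitely many possible $L''$. The local statements below do not use the signature, and we shall apply them to $L''$ without comment.

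Let $m(CP)$ be the mass of the Frobenius lattices with characteristic polynomial $CP$. Products over primes are taken in increasing order.

\begin{proposition}\label{prop.mass}
For admissible $H$,
\[m(CP)\ll q^{b/2}|D(h)|^{1/2}\sum_u\prod_\ell\Phi_\ell(H).\]
If $C_0=1$ and $a_+\ge1$, there is a constant $\gamma_C>0$ such that
\[m(CP)=\gamma_C\,q^{b/2}|D(h)|^{1/2}\sum_u\sum_\kappa\prod_\ell\Phi^\kappa_\ell(H).\]
\end{proposition}

\begin{proof}
The pair $(V,\ph)$ is the sum of $V_\pm$, of Hermitian spaces over cyclotomic fields, and of a Hermitian line $V_P$ over the CM field $E=\Q[T]/(P)$. By the Hasse principle for quadratic and Hermitian forms, the conjugacy class of $\ph$ is determined by its localizations. The real one is determined by $H$ and (F3).

Choose $u$ and one of the above classes for each $\ell$. There is at most one choice for almost all $\ell$, by Lemma \ref{lem.blocks} below. Call the collection \emph{global} if it comes from a Frobenius lattice. The Frobenius lattices in a global collection are parametrized by $I(\Q)\backslash I(\A_f)/(I(\A_f)\cap gKg^{-1})$, so their mass is
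\[\frac{\vol(I(\Q)\backslash I(\A))}{\vol I(\R)\,\prod_\ell\vol(I(\Q_\ell)\cap g_\ell K_\ell g_\ell^{-1})}.\]
Our measures are Tamagawa measures, apart from the factors $\frac12$. The numerator is thus a product of $2$ for each unitary factor, $1$ for each $\Or(m)$ with $m\ge2$, and $\frac12$ for each $\Or(1)$; see \cite{Weil}. The group $I(\R)$ is compact and its volume depends only on $C$. By the product formula for $D(h)$, the mass is a constant times $q^{b/2}|D(h)|^{1/2}\prod_\ell w(\ph_\ell)$. This proves the inequality.

Now let $C_0=1$. We claim that a collection is global exactly when $\prod_\ell\epsilon_\pm(\ph_\ell)=1$ for both signs. The local spaces $V_\pm$ have the global determinants \eqref{eq.dets} and are positive definite at infinity. So they come from rational spaces exactly when these conditions hold. In that case the Hasse invariants of the local spaces $V_P$ also satisfy the product formula. The two Hermitian lines over a quadratic extension of local fields have trace forms with equal determinants and opposite Hasse invariants \cite[Theorem 2.7]{Mil}. Hence the local Hermitian lines satisfy the norm residue product formula and come from a line over $E$. The sum $V_+\perp V_-\perp V_P$ is isometric to $V$ by Hasse--Minkowski, and the claim follows. The condition on $\epsilon_\pm$ is empty if $a_\pm\le1$. Averaging over $\kappa$ detects the remaining conditions.
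\end{proof}

\subsection{Local factors at mildly degenerate primes}
Fix a large constant $\ell_0$. In particular, primes $\ell>\ell_0$ exceed $n$ and do not divide $2D_L\disc(h_C)$.

\begin{defn}
A prime $\ell>\ell_0$ with $\ell\ne p$ is \emph{deep} for $H$ if one of the following holds.
\begin{enumerate}
\item[(D1)] $\deg\gcd(H,H')+\deg\gcd(H,h_C)\ge2$ in $\F_\ell[y]$.
\item[(D2)] $\ell^2\mid H(\pm2)$ for a sign with $a_\pm\ge1$.
\end{enumerate}
\end{defn}

We shall often assume
\begin{equation}\label{eq.star}
a_+\ge1,\quad\text{and either }a_-\ge1,\text{ or }C_0=1\text{ and }d_-\text{ is a square.}
\end{equation}
For $\ell\nmid\Delta(H)$, put
\begin{equation}\label{eq.lambda}
\lambda_H(\ell)=\sum_{\substack{y\in\F_\ell\\(Hh_C)(y)=0}}\Bigl(\frac{y^2-4}\ell\Bigr)+\sum_{\pm:\ a_\pm=2}\Bigl(\frac{-d_\pm}\ell\Bigr).
\end{equation}

\begin{lemma}\label{lem.blocks}
Let $\ell>\ell_0$.
\begin{enumerate}
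\item If $\ell\nmid\Delta(H)$, there is at most one class, and there is one under \eqref{eq.star}. It has $\epsilon_\pm=1$. Its weight is $1+\lambda_H(\ell)/\ell+O(\ell^{-2})$ if $\ell\ne p$, and $1+O(1/p)$ if $\ell=p$.
\item Assume \eqref{eq.star}. If $\ell\ne p$ divides $\Delta(H)$ and is not deep, then $\Phi_\ell(H)=1+O(1/\ell)$. If moreover $\ell\mid H(\pm2)$ and $\kappa$ involves $\epsilon_\pm$, then $\Phi_\ell^\kappa(H)=O(1/\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\ell\ne p$. By Hensel's lemma, $(L_\ell,\ph_\ell)$ is an orthogonal sum of unimodular blocks, indexed by the irreducible factors of $CP$ modulo $\ell$ up to $T\mapsto T^{-1}$. Weights multiply over the blocks. Conversely, any collection of blocks with $\det V_\pm=d_\pm$ has the determinant of $L_\ell$ and spinor norm $qu$, so it occurs.

Suppose that the minimal polynomial on a block is separable modulo $\ell$. The block is then a unimodular quadratic lattice of prescribed determinant, or a unimodular Hermitian lattice over an \'etale $\Z_\ell$-algebra. It is unique. If all blocks are of this kind, the weight is $\ell^{\dim I}/\#I^\circ(\F_\ell)$. The orders of the finite classical groups give (1).

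In (2), exactly one block is not of this kind. There are four cases.

\emph{A double root of $H$.} Let $h_2$ be the corresponding quadratic factor of $h$, and let $R_0=\Z_\ell[y]/(h_2)$. The block is a module over $R_0\otimes\mathfrak o$, where $\mathfrak o$ is an \'etale quadratic $\Z_\ell$-algebra. A lattice over a quadratic order is invertible over its multiplier ring. So the block is free of rank one over $R'\otimes\mathfrak o$ for an order $R'\supset R_0$. Every unit of $R'$ is a norm, so each $R'$ gives one class. Its automorphism group is the norm one group, of volume $|\disc R'|_\ell^{1/2}(1+O(1/\ell))$. Its weight is therefore $[R':R_0]^{-1}(1+O(1/\ell))$. There is at most one $R'$ of each index, so the sum is $1+O(1/\ell)$.

\emph{A common root of $H$ and $h_C$ other than $\pm2$.} The block is a unimodular Hermitian lattice of rank $m+1$ over an algebra $\mathfrak o$ as above. The isometry has an eigenvalue $\zeta$ of multiplicity $m$ and a simple eigenvalue $\beta$. Put $j=v_\ell(\beta-\zeta)$. There is one class for each $0\le i\le j$, where $i$ is the valuation of the length of a primitive $\beta$-eigenvector. The $\zeta$-eigenlattice is the sum of a unimodular lattice of rank $m-1$ and $\langle\ell^i\rangle$. Up to factors $1+O(1/\ell)$, its unitary group has volume $\ell^{-i(m-1)}$, and the gluing condition has index $\ell^i$. As $|D(h)|_\ell^{1/2}=\ell^{-jm}$, the sum of the weights is $\sum_{i\le j}\ell^{-(j-i)m}(1+O(1/\ell))=1+O(1/\ell)$.

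\emph{$\ell\,\|\,H(\pm2)$ with $a=a_\pm\ge1$.} By symmetry take the plus sign. The block spans $V_+\perp V_1$, where $V_1$ is a Hermitian line over a ramified quadratic field with uniformizer $\ph-1$. Let $\Lambda$ and $\Lambda_1$ be its intersections with the two summands. The cyclic module $\Lambda_1^\vee/\Lambda_1$ is killed by $\ph-1$. It is nontrivial because $\det V_1$ has odd valuation, so it has order $\ell$. Hence $\Lambda=\Lambda_0\perp\langle\ell t\rangle$, with $\Lambda_0$ unimodular and $t$ a unit.

Each of the two Hermitian lines contains a unique such $\Lambda_1$. Gluing determines the square class of $t$, and the two lines give different square classes. Then $d_+$ determines $\Lambda_0$. We get one class if $a=1$, and two classes with opposite values of $\epsilon_+$ if $a\ge2$. The automorphism group has index two in $\Or(\Lambda)\times\mathrm U(V_1)$. The second factor has volume $2\ell^{-1/2}$. The first has volume $1$ if $a=1$, and $2\ell^{-(a-1)/2}(1+O(1/\ell))$ if $a\ge2$. As $|D(h)|_\ell^{1/2}=\ell^{-a/2}$, each weight is $1$ if $a=1$, and $\frac12+O(1/\ell)$ if $a\ge2$. This also proves the assertion on $\Phi_\ell^\kappa$.

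\emph{$\ell\mid H(-2)$ with $a_-=0$.} By \eqref{eq.star}, $H(-2)$ has even valuation. The block is a binary unimodular lattice of prescribed determinant. It has two rotations with the required trace, and they are conjugate by a reflection. So there is one class. Its centralizer has volume $1+O(1/\ell)$, and $D(h)$ is a unit.
\end{proof}

\subsection{A uniform bound}
We first show that the local factors are constant on explicit balls.

\begin{lemma}\label{lem.constant}
There is a constant $A\ge2$ such that $\Phi_\ell^\kappa(\tilde H)=\Phi_\ell^\kappa(H)$ whenever $\tilde H\equiv H\bmod(\ell\Delta(H))^A$. The same holds for the sum of the weights over all spinor norms.
\end{lemma}

\begin{proof}
At $p$, the class of $H$ modulo $p^j$ determines those of $h''$ and $q\alpha$, so it suffices to treat (F1). Write $\Delta=\Delta(H)$ and $R=\Z_\ell[T]/(P)$. Both $P'(T)$ and the resultant of $P$ with the radical of $C$ divide $\Delta^2$ in $R$. By Hensel's lemma, $\tilde P$ has a unique root $\tilde T\in R$ congruent to $T$ modulo $(\ell\Delta)^{A-2}$. By uniqueness, the involution $T\mapsto T^{-1}$ inverts $\tilde T$.

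Given $\ph$, let $\tilde\ph$ act as $\ph$ on $\ker C(\ph)$ and as $\tilde T$ on $\ker P(\ph)$. This is an isometry with characteristic polynomial $C\tilde P$, and $\tilde\ph-\ph\in(\ell\Delta)^{A-4}\Z_\ell[\ph]$. For $A$ large, it lies in $K_\ell$ and has the same spinor norm as $\ph$. It also has the same centralizer and the same spaces $V_\pm$, and $|D(\tilde h)|_\ell=|D(h)|_\ell$. Exchanging $H$ and $\tilde H$ inverts the construction.
\end{proof}

\begin{proposition}\label{prop.uniform}
For every $\eps>0$, we have $\Phi_\ell(H)\ll_\eps|\Delta(H)|_\ell^{-\eps}$, uniformly in $\ell$, $q$ and $H$.
\end{proposition}

\begin{proof}
It suffices to treat (F1) with $K_\ell=\Or(L_\ell)$ and no condition on the spinor norm. Identify monic polynomials $h$ with points of $\A^k$. Let $Y$ be the variety of pairs $(\ph,h)$ with $\Delta(h)\ne0$ and with $\ph\in\Or(V)$ semisimple of characteristic polynomial $CP$. The map $Y\to\A^k$ is smooth, since over $\Delta\ne0$ it is \'etale locally a product with fibre $\Or(V)/I$. Multiply $D(h)$ by the Gram determinant of $\frac12\mathrm{tr}(XY)$ on $(\Lie I)^\perp$. This gives a nowhere vanishing section $\omega$ of $(\Omega^{\rm top}_{Y/\A^k})^{\otimes2}$. For a finite extension $F$ of any $\Q_\ell$, put
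\[S_F(h)=\int_{Y_h(F)\cap\Or(L\otimes\mathcal O_F)}|\omega|^{1/2}.\]
Decomposing into orbits shows that $S_F(h)$ is the sum of the weights times $\vol\Or(L\otimes\mathcal O_F)$, up to a power of $2$ depending only on $C$. For $F=\Q_\ell$ this volume is $\asymp1$.

\emph{Step 1: $S_F$ is bounded on $\mathcal O_F^k$ for each fixed $F$.} By compactness we may work near one polynomial $h_0$, possibly with $\Delta(h_0)=0$. Factor $CP=\chi_1\chi_2$, where $\chi_1$ collects the roots that tend to $1$ as $h\to h_0$. The resultant of the two factors has bounded valuation. So the lattice contains, with bounded index, an orthogonal sum $L_1\perp L_2$ of $\ph$-stable lattices belonging to the two factors. These lie in finitely many isometry classes.

Neither $\ph|_{L_1}$ nor $-\ph|_{L_2}$ has the eigenvalue $-1$, so both have determinant one. The centralizer of $\ph$ is the product of their centralizers, and its discriminant factor is bounded by the product of theirs. Hence $S_F(h)$ is at most a constant times a sum of products of two normalized orbital integrals on special orthogonal groups. The number of terms is bounded, since a characteristic polynomial belongs to boundedly many semisimple conjugacy classes over $F$. Theorem \ref{thm.kottwitz} proves the claim.

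\emph{Step 2: for each $s\ge1$, we have $\int_{\Z_\ell^k}S_{\Q_\ell}^s\,dh\ll_s1$ uniformly in $\ell$.} Let $Y_s$ be the $s$-fold fibre product of $Y$ over $\A^k$, with the bicanonical form $\omega_s=\omega^{\boxtimes s}\otimes(dh)^2$. Then $\int S_F^s\,dh$ is the integral of $|\omega_s|^{1/2}$ over the integral points of $Y_s(F)$. Choose a resolution of the closure of $Y_s$ in $\Or(V)^s\times\A^k$ that is an isomorphism over $Y_s$ and has normal crossing boundary $\bigcup E_i$. Let $m_i$ be the order of $\omega_s$ along $E_i$.

Take an algebraic point of $E_i$ lying on no other component. Its image is integral over some completion $F$ of its field of definition. If $m_i\le-2$, the integral over $F$ diverges near this point, contrary to Step 1. So all $m_i\ge-1$.

For large $\ell$ the resolution and $\omega_s$ have good reduction, and we integrate over residue discs as in Denef's formula \cite{Den}. Put $N=\dim Y_s$. A disc whose centre lies on exactly $j$ boundary components contributes $O(\ell^{-N+j/2})$, and there are $O_s(\ell^{N-j})$ such discs. The total is $O_s(1)$. Step 1 covers the remaining primes.

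\emph{Step 3.} By Lemma \ref{lem.constant}, $S_{\Q_\ell}$ is constant on a ball around $h$ of volume $|\ell\Delta(h)|_\ell^{Ak}$. Step 2 gives
\[S_{\Q_\ell}(h)\ll_s|\ell\Delta(h)|_\ell^{-Ak/s}.\]
If $\ell\mid\Delta(h)$, take $s\ge2Ak/\eps$. Otherwise use Lemma \ref{lem.blocks}(1) for $\ell>\ell_0$ and Step 1 for $\ell\le\ell_0$.
\end{proof}

\begin{corollary}\label{cor.single}
For every $C$ and every admissible $H$, we have $m(CP)\ll_\eps q^{b/2+\eps}$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop.mass}, noting that $D(h)\ll1$. The primes dividing $p\Delta(H)$ and those up to $\ell_0$ contribute $O(q^\eps)$ by Proposition \ref{prop.uniform}. At the other primes, $\lambda_H$ is the character of a sum of representations induced from nontrivial quadratic characters. These belong to $E$ and the cyclotomic fields over their real subfields, and to the imaginary fields $\Q(\sqrt{-d_\pm})$. By Lemma \ref{lem.blocks}(1), these primes contribute at most $q^\eps$ times a product of Hecke $L$-values at $1$. The $L$-functions have bounded degree and conductor $q^{O(1)}$, so their values are $O(q^\eps)$.
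\end{proof}

\section{Averaging over Frobenius Polynomials}

\subsection{Setup and strategy}
In this section $L$ is one of the lattices \eqref{eq.K3lattices} and $p\nmid2D_L$. Let $M_C(q)=\sum_Hm(CP)$. Put $\sigma=1$ if $a_-\ge1$, and $\sigma=\frac12$ if $a_-=0$.

\begin{theorem}\label{thm.types}
Suppose $a_+\ge1$ and let $q\to\infty$.
\begin{enumerate}
\item If $C_0=1$, then $M_C(q)=(c_C(q)+o(1))\,q^{b/2+k-1+\sigma}$ with $c_C(q)\asymp1$.
\item If $a_-\ge1$, then $M_C(q)\ll q^{b/2+k}$.
\end{enumerate}
\end{theorem}

Assume that we are in one of these cases, and fix $u$. For $x=(x_1,\dots,x_k)$, put
\[H_x=(y+2)(qy^{k-1}+x_1y^{k-2}+\dots+x_{k-1})+(-1)^ke,\qquad e=\begin{cases}x_k&a_-\ge1,\\ux_k^2&a_-=0.\end{cases}\]
Then \eqref{eq.star} holds. By Lemma \ref{lem.shape}, each $H$ that occurs with spinor norm $qu$ is $H_x$ for a unique $x\in\Z^k$ with $x_k>0$. We write $\Delta(x)$ and $\Phi_\ell(x)$ for the values at $H_x$, and put
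\[\mu_\ell=\int_{\Z_\ell^k}\Phi_\ell(x)\,dx.\]
Write $x=(q\tau_1,\dots,q\tau_{k-1},q^\sigma\tau_k)$, so that $h$ depends only on $\tau$. Let $\Omega\subset\R^k$ be the set where $\tau_k>0$ and $h$ has $k$ distinct roots in $(-2,2)$. It is nonempty, bounded, open and semialgebraic. The constant in Theorem \ref{thm.types}(1) will be
\begin{equation}\label{eq.constant}
c_C(q)=\gamma_C\sum_u\Bigl(\int_\Omega|D(h)|^{1/2}\,d\tau\Bigr)\prod_\ell\mu_\ell.
\end{equation}

Fix a box in $\tau$-space and let $\cB$ be the corresponding set of $x\in\Z^k$. Its sides have length $\gg q^{1/2}$. Implied constants may now depend on the box. A subset of $\cB$ is \emph{sparse} if its proportion is $O(q^{-c})$ for some $c>0$. By Corollary \ref{cor.single}, sparse sets contribute only to the error terms.

Put $\delta=1/(20(A+1))$ and $z=(\log q)^{A_1}$. Here $A_1\ge2$ is a constant, depending only on $L$, that will be chosen in Proposition \ref{prop.large}. A prime is \emph{small} if it is at most $z$, or if it equals $p$ and $p\le q^\delta$. For $\Delta(x)\ne0$, let
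\[\Psi(x)=\prod_{\ell\text{ small or deep}}\Phi_\ell(x),\qquad n(x)=\prod_{\ell\text{ small or deep}}\ell^{v_\ell(\Delta(x))}.\]
Put $\Psi(x)=0$ if $\Delta(x)=0$. We show that $\Psi$ approximates the full product outside a sparse set, and then compute its mean.

\subsection{Deep primes}

\begin{lemma}\label{lem.density}
There is a constant $g\ge1$ such that the following hold.
\begin{enumerate}
\item For $j\ge1$, the set of $x\in\Z_\ell^k$ with $\ell^j\mid\Delta(x)$ has measure $\ll\min(\ell^{-1},\ell^{-j/g})$.
\item The set of $x\in\Z_\ell^k$ for which $\ell$ is deep has measure $\ll\ell^{-2}$.
\item The $x\in\cB$ with $\Delta(x)=0$, or with a deep prime exceeding $q^\delta$, are sparse. If $p>q^\delta$, so are those with $p\mid\Delta(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $\Delta(x)$ has bounded degree. Its leading coefficient in $x_k$ is a fixed nonzero integer times a power of $q$. It is also nonzero modulo $p$, since over $\overline\F_p$ there are separable polynomials of degree $k-1$ prime to $h_C$. This gives (1), and the assertions of (3) on $\Delta(x)=0$ and on $p$.

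For (D1) we use Ekedahl's argument \cite{Eke}. The condition defines a closed subset of codimension at least two in the space of monic $h$. So it implies $\ell\mid R(\tau_1,\dots,\tau_{k-1})$ for a fixed nonzero polynomial $R$, once $\ell_0$ is large. Given $x_1,\dots,x_{k-1}$, the congruence $\Delta(x)\equiv0$ leaves $O(1)$ classes for $x_k$ modulo $\ell$. The measure is therefore $O(\ell^{-2})$. The value of $R$ is zero for a proportion $O(1/q)$ of $\cB$. Otherwise its numerator has $O(1)$ prime factors above $q^\delta$, and each leaves a proportion $O(q^{-\delta})$ of the $x_k$.

For (D2), suppose first that $k\ge2$ or $a_-\ge1$. Each relevant value $H_x(\pm2)$ is linear, with coefficient $\pm1$ or $4$, in a coordinate ranging over an interval of length $\asymp q$. So the measure is $O(\ell^{-2})$. The primes $q^\delta<\ell\ll\sqrt q$ affect a proportion $\ll\sum(\ell^{-2}+q^{-1})\ll q^{-\delta}$.

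If $k=1$ and $a_-=0$, the condition is $\ell^2\mid4q-ux_1^2$. It has at most two solutions modulo $\ell^2$, so the primes $q^\delta<\ell\le q^{1/3}$ affect $O(q^{1/2-\delta}+q^{1/3})$ values of $x_1$. For larger $\ell$ we have $4q=ux_1^2+t\ell^2$ with $0<|t|\ll q^{1/3}$. For each $t$, the divisor bound in quadratic fields gives $O(q^\eps)$ solutions in our range.
\end{proof}

Let $r(\ell^j)=\min(\ell^{-1},\ell^{-j/g})$ for small $\ell$, and $r(\ell^j)=\min(\ell^{-2},\ell^{-j/g})$ otherwise. Put $\eta=1/(12gA_1)$. The sum $\sum_{j\ge1}r(\ell^j)\ell^{3\eta j}$ is $O(\ell^{-1+3g\eta})$ for small $\ell$ and $O(\ell^{-3/2})$ otherwise. Since $z^{3g\eta}=(\log q)^{1/4}$, for every constant $c$ we have
\begin{equation}\label{eq.rankin}
\prod_\ell\Bigl(1+c\sum_{j\ge1}r(\ell^j)\ell^{3\eta j}\Bigr)\ll q^\eps.
\end{equation}

\begin{lemma}\label{lem.n}
The $x\in\cB$ with $n(x)>q^{2\delta}$ are sparse.
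\end{lemma}

\begin{proof}
By Lemma \ref{lem.density}(3), we may assume that all prime factors of $n(x)$ are at most $q^\delta$. Then $n(x)$ has a divisor $\nu$ with $q^\delta<\nu\le q^{2\delta}$. Consider the condition that $\nu\mid\Delta(x)$ and that each prime factor of $\nu$ is small or deep. It depends only on $x$ modulo $\nu^2\le q^{1/2}$. So it holds for a proportion $\ll\prod_{\ell^j\|\nu}c\,r(\ell^j)$ of $\cB$, for a constant $c$. Multiply by $(\nu/q^\delta)^\eta\ge1$ and sum over $\nu$. By \eqref{eq.rankin}, the total is $O(q^{\eps-\delta\eta})$.
\end{proof}

\subsection{Large primes}

\begin{proposition}\label{prop.large}
If $A_1$ is large enough, then for all $x\in\cB$ outside a sparse set with $H_x$ admissible, we have
\[\prod_\ell\Phi_\ell(x)=(1+o(1))\Psi(x),\qquad\prod_\ell\Phi_\ell^\kappa(x)=o(\Psi(x))\quad(\kappa\ne1),\]
uniformly in $x$.
\end{proposition}

\begin{proof}
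Discard the sparse sets of Lemmas \ref{lem.density} and \ref{lem.n}. Each value of $H_x(2)$ or $H_x(-2)$ is taken by a proportion $O(q^{-1/2})$ of $\cB$. We may therefore also assume $|H_x(\pm2)|>q^{1/4}$. For each sign with $a_\pm\ge1$, we then have
\[|H_x(\pm2)|=n_1^\pm n_2^\pm,\qquad n_1^\pm\le q^{2\delta},\quad n_2^\pm>1,\]
where $n_2^\pm$ is a product of distinct primes that are neither small, deep nor equal to $p$. If $\kappa$ involves $\epsilon_\pm$, then $\Phi_\ell^\kappa=O(1/z)\,\Phi_\ell$ at any $\ell\mid n_2^\pm$, by Lemma \ref{lem.blocks}(2). As $|\Phi_\ell^\kappa|\le\Phi_\ell$ at all primes, the second assertion follows from the first.

There are $O(\log q)$ primes above $z$ that divide $p\Delta(x)$. Those not counted in $\Psi$ contribute $1+O(1/z)$ each. By Lemma \ref{lem.blocks}(1), it remains to prove
\begin{equation}\label{eq.tail}
\sum_{\ell>z,\ \ell\nmid p\Delta(x)}\frac{\lambda_{H_x}(\ell)}\ell=o(1).
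\end{equation}
The roots of $h_C$ contribute to \eqref{eq.lambda} a fixed Artin character $\lambda_C$ with no trivial constituent. Its contribution to \eqref{eq.tail} is the tail of a convergent series.

The roots of $H_x$ contribute the character of the signed permutation representation on the $k$ pairs of inverse roots of $P$. At a prime $\ell\mid n_2^+$, inertia exchanges the two roots in one pair and fixes all the others. As $P$ is irreducible, the Galois group contains all $k$ such sign changes and permutes them transitively. So this representation is irreducible, and it is ramified at every prime dividing $n_2^+$. Likewise, if $a_\pm=2$, the character of $\Q(\sqrt{-d_\pm})$ is ramified at every prime dividing $n_2^\pm$.

Each of these representations is faithful on the Galois group of a field of bounded degree and discriminant $q^{O(1)}$. Apply Theorem \ref{thm.LS} with $\beta$ so small that there are $O(q^\delta)$ exceptional fields, and choose $A_1>A_0$. An exceptional field leaves $O(q^\eps)$ choices for the corresponding $n_2^\pm$, which divides its discriminant. So if $x$ gives an exceptional field, one of $H_x(\pm2)$ lies in a set of $O(q^{3\delta+\eps})$ integers. Such $x$ are sparse. For the other $x$, partial summation gives \eqref{eq.tail}.
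\end{proof}

\subsection{Small primes}

\begin{lemma}\label{lem.mu}
For $\ell\ne p$ we have $\mu_\ell=1+\lambda_C(\ell)/\ell+O(\ell^{-3/2})$, and $\mu_p=1+O(p^{-1/2})$. If $C_0=1$ and $u=1$, then $\prod_\ell\mu_\ell\gg1$.
\end{lemma}

\begin{proof}
The estimate for $\mu_p$ follows from Lemma \ref{lem.blocks}(1), Proposition \ref{prop.uniform} and Lemma \ref{lem.density}(1). Let $\ell\ne p$ be larger than $\ell_0$. The deep set contributes
\[\ll\sum_{j\ge1}\min(\ell^{-2},\ell^{-j/g})\ell^{\eps j}\ll\ell^{-3/2}\]
to $\mu_\ell$. The rest of the set $\ell\mid\Delta(x)$ has measure $O(1/\ell)$, and $\Phi_\ell=1+O(1/\ell)$ there. It thus suffices to show that $\lambda_{H_x}(\ell)-\lambda_C(\ell)$ has mean $O(1/\ell)$.

If $k\ge2$ or $a_-\ge1$, each value $H_x(y)$ with $y\ne-2$ is equidistributed modulo $\ell$. So is $H_x(-2)$ if $a_-\ge1$. The claim follows from $\sum_y\bigl(\frac{y^2-4}\ell\bigr)=-1$. If $k=1$ and $a_-=0$, each term is the Legendre symbol of a constant multiple of $4q-ux_1^2$, whose mean is $O(1/\ell)$.

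For the last assertion we need a lower bound at each fixed $\ell$, uniform in $q$. The lattice $L_\ell$ has $U^{10}$ as an orthogonal summand. Write $L_\ell=U\perp L''$. The other nine planes contain $18\ge a_-$ orthogonal vectors with $Q=\pm1$. Let $\ph''$ be the product of the reflections in $a_-$ of them. Multiply it by a rotation close to $1$, with distinct eigenvalues different from $\pm1$, of a nondegenerate subspace of dimension $2k-2$ orthogonal to these vectors. Put
\[\ph_\ell=\mathrm{diag}(t,t^{-1})\perp\ph'',\]
with $t\in\Z_\ell^\times$ if $\ell\ne p$ and $t\in q^{-1}\Z_p^\times$ if $\ell=p$. The first summand has spinor norm $t$. We choose $t$ so that $\theta(\ph_\ell)=q$ and $\Delta\ne0$. Then $\ph_\ell$ satisfies (F1) or (F2), and by \eqref{eq.dets} its polynomial is $H_x$ for some $x\in\Z_\ell^k$. Its weight and $v_\ell(\Delta(x))$ take finitely many values as $q$ varies, since $t$, or $qt$ if $\ell=p$, can be drawn from a fixed finite set. Lemma \ref{lem.constant} now gives $\mu_\ell\gg_\ell1$.
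\end{proof}

\begin{proposition}\label{prop.small}
The mean of $\Psi$ over $\cB$ is $\prod_\ell\mu_\ell+o(1)$.
\end{proposition}

\begin{proof}
For $j\ge0$, put $\psi_{\ell^{j+1}}(x)=\Phi_\ell(x)-1$ if $v_\ell(\Delta(x))=j$ and $\ell$ is small or deep for $x$. Put $\psi_{\ell^{j+1}}(x)=0$ otherwise. Extend multiplicatively to functions $\psi_\nu$ for $\nu\ge1$. Then $\Psi(x)=\sum_\nu\psi_\nu(x)$ if $\Delta(x)\ne0$, and $\psi_\nu$ has period $\nu^A$ by Lemma \ref{lem.constant}.

We have $\psi_\ell\ll1/\ell$, and $\psi_\ell=0$ unless $\ell$ is small. For $j\ge1$ we have $\psi_{\ell^{j+1}}\ll_\eps\ell^{\eps j}$, and its support has measure $O(r(\ell^j))$. Together with \eqref{eq.rankin}, these bounds give
\[\sum_\nu|\psi_\nu(x)|\ll q^\eps,\qquad\sum_\nu\nu^\eta|\psi_\nu(x)|\ll q^\eps n(x)^{2\eta},\qquad\sum_\nu\nu^\eta\int|\psi_\nu|\ll q^\eps,\]
where the integral is over $\widehat\Z^k$.

Truncate the sum at $\nu\le q^{5\delta}$. If $n(x)\le q^{2\delta}$, the second bound shows that the error is $O(q^{\eps-\delta\eta})$. The other $x$ are sparse, and the first bound shows that they are negligible. By periodicity, the mean of $\psi_\nu$ over $\cB$ is $\int\psi_\nu+O(\nu^Aq^{\eps-1/2})$. These errors sum to $O(q^{\eps-1/4})$ by the choice of $\delta$. The third bound allows us to complete the sum over $\nu$. So the mean of $\Psi$ is
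\[\prod_\ell\Bigl(1+\sum_{j\ge0}\int\psi_{\ell^{j+1}}\Bigr)+o(1).\]
The factor at a small prime is $\mu_\ell$, and every other factor is $1+O(\ell^{-3/2})$. Lemma \ref{lem.mu} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.types}]
The $x$ for which $P$ has a cyclotomic factor are sparse, since each such factor leaves at most two values of $x_k$. If $p$ divides the second coefficient of $H_x$, then either $p$ is small and $\Psi(x)=0$, or $x$ lies in a sparse set. Also $\Psi\ll q^\eps$. In case (1), Propositions \ref{prop.mass} and \ref{prop.large} and Corollary \ref{cor.single} therefore give
\[M_C(q)=(1+o(1))\,\gamma_Cq^{b/2}\sum_u\sum_{x:\ \tau\in\Omega}|D(h)|^{1/2}\Psi(x)+o(q^{b/2+k-1+\sigma}).\]
In case (2) they give the corresponding upper bound. Approximate $|D(h)|^{1/2}1_\Omega$ from above and below by step functions, and apply Proposition \ref{prop.small} on each box. This yields \eqref{eq.constant}. The bounds on the constant follow from Lemma \ref{lem.mu}.
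\end{proof}

\section{Frequencies of Picard Rank Jumps}

\subsection{Short algebraic classes}
We must discard the Frobenius lattices with roots. For quartics we must also discard the polarizations that are not very ample.

\begin{lemma}\label{lem.short}
Fix $Q_0$. The Frobenius lattices with characteristic polynomial $CP$ whose algebraic lattice contains a nonzero $v$ with $Q(v)\le Q_0$ have mass $O(q^{(b-1)/2+\eps})$.
\end{lemma}

\begin{proof}
Let $S$ be the saturation of the span of the vectors $\ph^iv$. It is positive definite, has rank $j\ge1$, and has bounded discriminant. Its orthogonal complement $L_1$ in $gL$ has signature $(b-j,2)$ and lies in one of finitely many genera. Restricting $\ph$ gives a Frobenius lattice for $L_1$, with the full orthogonal groups as level and with the same $P$. Given this restriction, there are $O(1)$ choices for $S$, $\ph|_S$, the gluing and the level structure. Apply Corollary \ref{cor.single} to $L_1$.
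\end{proof}

\subsection{Picard ranks and Mordell--Weil ranks}

\begin{proposition}\label{prop.rank}
Let $L$ be as in \eqref{eq.K3lattices} and let $1\le a\le b$. The Frobenius lattices with $a_+=a$ have mass $(c+o(1))\,q^{b-(a-1)/2}$, with $c=c(q)\asymp1$. Those with $a_+\ge a$ and a root have mass $O(q^{b-a/2+\eps})$.
\end{proposition}

\begin{proof}
Let $C_*=(T-1)^a$ if $n-a$ is even, and $C_*=(T-1)^a(T+1)$ if $n-a$ is odd. In both cases $k-1+\sigma=(n-a-1)/2$. So Theorem \ref{thm.types}(1) gives the main term, with $c=c_{C_*}(q)$. By Lemma \ref{lem.shape}(3), the number of $H$ that occur is $O(q^{(n-a-1)/2})$ for $C_*$, and $O(q^{(n-a-2)/2})$ for any other $C$ with $a_+\ge a$. Now apply Corollary \ref{cor.single} and Lemma \ref{lem.short}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
We use Proposition \ref{prop.dictionary}(1), with $b=19$. Part (1) is Proposition \ref{prop.rank} with $a=\rho-1$.

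The condition $\rho(\overline X)=\rho$ means $k=11-\rho/2$, so that $b/2+k=19-(\rho-3)/2$. Two families have mass $O(q^{b/2+k-1/2+\eps})$. The first consists of the Frobenius lattices with $a_+a_-=0$, by Lemma \ref{lem.shape}(3) and Corollary \ref{cor.single}. The second consists of those with a root, by Lemma \ref{lem.short}. Theorem \ref{thm.types}(2) then gives the upper bound in (3). Theorem \ref{thm.types}(1) for $C=(T-1)^{\rho-2}(T+1)$ gives the lower bound.

If $\rho=4$, then $C$ has degree three. The only possibilities with $a_+a_-\ne0$ are $(T-1)^2(T+1)$ and $(T-1)(T+1)^2$. This proves (2), with $c(q)$ the sum of their two constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.elliptic}]
By Propositions \ref{prop.dictionary}(2) and \ref{prop.rank}, the weighted number of ordinary elliptic K3 surfaces of rank $r$ is $(c'_r(q)+o(1))\,q^{18-(r-1)/2}$. The groupoid of elliptic K3 surfaces with a section is the quotient of the set of corresponding pairs $(g_4,g_6)$ by $\mathrm{PGL}_2(\F_q)\times\F_q^\times$. This group has order $(1+o(1))q^4$, and there are $q^{22}$ pairs in all.
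\end{proof}

\subsection{Quartic surfaces}
Take $d=2$ and $p\ge11$. By Saint-Donat \cite{SD}, an ample class $\xi$ of degree four is very ample unless some $e\in\Pic\overline X$ has $e^2=0$ and $e\cdot\xi\in\{1,2\}$. In that case $4e-(e\cdot\xi)\xi$ is a nonzero vector of bounded length in the algebraic lattice. By Lemma \ref{lem.short}, Theorem \ref{thm.main} remains true for smooth quartics. The number of quartic forms is $\#\mathrm{GL}_4(\F_q)$ times the weighted number of surfaces, and there are $q^{35}$ forms in all. Hence the proportion $\delta_q$ of forms that define a smooth ordinary surface with $\rho(\overline X)\ge4$ satisfies
\begin{equation}\label{eq.quartic}
\delta_q=(c(q)+o(1))\,q^{-1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.quartic}]
In the two products \eqref{eq.constant} that make up $c(p)$, we have $a_-\ge1$. So for $\ell\ne p$, the factor $\mu_\ell$ is an integral over all monic $h\in\Z_\ell[y]$. It depends on $p$ only through its class in $\Z_\ell^\times/\Z_\ell^{\times2}$. By Lemma \ref{lem.mu}, the products converge uniformly and $\mu_p\to1$. Dirichlet's theorem now shows that $c(p)$ has a mean value $\bar c/2$ over the primes, which is positive since $c(p)\gg1$. By \eqref{eq.quartic},
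\[\Sigma:=\sum_{p\le B}\delta_p\sim\bar c\,\frac{\sqrt B}{\log B}.\]
For distinct $p,p'\le B$, the forms with coefficients in $[-Z,Z]$ are equidistributed modulo $pp'$, with relative error $O(B^2/Z)=o(1)$ in each class. So $\pi_G(B)$ has mean $(1+o(1))\Sigma$ and second moment $(1+o(1))\Sigma^2+O(\Sigma)$. Chebyshev's inequality completes the proof.
\end{proof}

\begin{corollary}\label{cor.all}
Let $q=p^f\to\infty$ with $f\ge3$. If $p\ge11$, the proportion of all smooth quartics over $\F_q$ with $\rho(\overline X)\ge4$ is $(c(q)+o(1))\,q^{-1/2}$. If $p\ge5$, the proportion of all pairs $(g_4,g_6)$ that define an elliptic curve of rank at least two is $(c'_2(q)+o(1))\,q^{-1/2}$.
\end{corollary}

\begin{proof}
In each family the Hasse invariant is a polynomial of degree less than $p$ in the coefficients. It is nonzero, since ordinary members exist. It therefore vanishes on a proportion at most $p/q\le q^{-2/3}$. The equations that do not define K3 surfaces have proportion $O(1/q)$. Now use \eqref{eq.quartic} and Theorem \ref{thm.elliptic}.
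\end{proof}

\subsection{Further generalizations}
Three questions are not settled here. Over $\F_p$ and $\F_{p^2}$, and for the higher ranks over any field, removing the ordinarity hypothesis requires a count of the non-ordinary points. An asymptotic formula in Theorem \ref{thm.main}(3) for $\rho\ge6$ requires the Hasse conditions attached to $C_0$, which we only bounded from above. Finally, Theorem \ref{thm.quartic} is a statement about a family, and it does not give the square root law for any individual quartic over $\Q$.

\end{document}
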